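\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Centres of Hecke algebras\\ of crystallographic global quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

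\begin{document}

\begin{abstract}
We study the centre of the Hecke algebra of a complex torus with an irreducible
linear action of a finite group, at every value of the parameters. The algebra is
always prime. It satisfies a polynomial identity exactly when an explicit
commutator form has finite order, and it is then a finite module over its centre,
which is a normal domain. As an application we prove the conjectures of Etingof,
Gan and Oblomkov on the structure of generalised double affine Hecke algebras of
affine type. In particular, for very general parameters with $q=1$ these are
Azumaya algebras over the solution spaces of a multiplicative Deligne--Simpson
problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to describe the centres of the Hecke algebras attached to complex tori
with finite group actions. We use the answer to prove the conjectures of Etingof,
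Gan and Oblomkov on the centres and representations of generalised double affine
Hecke algebras (abbreviated GDAHA) of higher rank.

Large centres are typical of Cherednik algebras at special values of the quantum
parameter. Etingof and Ginzburg \cite{EG} showed that a symplectic reflection
algebra at the classical parameter is finite over its centre, and for wreath
products they related the centre to a Calogero--Moser space. Oblomkov proved
multiplicative analogues for the double affine Hecke algebras of type $A$
\cite{Ob1} and of rank one \cite{Ob2}. Etingof, Oblomkov and Rains \cite{EOR}
attached a GDAHA of rank one to each of the diagrams $\widetilde D_4$,
$\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$, and showed that it quantises
a del Pezzo surface.

GDAHA of arbitrary rank $n$ were defined in \cite{EGO}. The authors conjectured
\cite[\S5]{EGO} that these algebras are finite over their centres when a parameter
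$q$ is a root of unity, and that for generic parameters with $q=1$ their simple
modules are classified by a character variety of a punctured sphere. In type
$\widetilde D_4$ the algebra is that of Sahi \cite{Sa}, which has a polynomial
representation, and the identification with the character variety was proved by
Chalykh and Ryan \cite{CR}. To our knowledge the conjectures have remained open in
types $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ for all $n\geq2$. Our
argument uses no polynomial representation and treats all types at once.

\subsection{Hecke algebras of global quotients}\label{subsec:hecke}

Let $V=\C^n$, let $W\subset U(n)$ be a finite irreducible subgroup with $|W|>2$,
and let $L\subset V$ be a $W$-stable lattice of rank $2n$. Put $G=L\rtimes W$, so
that $[V/G]$ is the global quotient $[(V/L)/W]$. We do not assume that $W$ is
generated by reflections.

Let $V^\circ\subset V$ be the set of \emph{regular} points, those with trivial
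stabiliser. A \emph{mirror} is an affine complex hyperplane $Y$ whose pointwise
stabiliser $G_Y$ is non-trivial. The group $G_Y$ is generated by the rotation $s_Y$
about $Y$ through an angle $2\pi/n_Y$. A small arc about $Y$ through this angle
defines an element $T_Y$ of the orbifold braid group $\pi_1(V^\circ/G)$, up to
conjugacy. Following Etingof \cite{Et}, but with numerical parameters, the
\emph{Hecke algebra} $\HH$ is the quotient of $\C\pi_1(V^\circ/G)$ by the relations
\begin{equation}\label{eq:hecke}
 T_Y^{n_Y}=\kappa_Y+a_{Y,1}T_Y+\dots+a_{Y,n_Y-1}T_Y^{n_Y-1}.
\end{equation}
Here $\kappa_Y\in\C^\times$ and $a_{Y,i}\in\C$ depend only on the $G$-orbit of $Y$.
The braid group is finitely generated, and hence so is $\HH$. See \cite{DM} for
recent work on these algebras when $G$ is a reflection group.

If we keep the $\kappa_Y$ and set all $a_{Y,i}$ to zero, a small loop in $V^\circ$
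around $Y$ becomes the scalar $\kappa_Y$. We obtain a twisted group algebra
$A=\bigoplus_{g\in G}\C\theta_g$. Define the \emph{commutator form} $\bq$ and its
radical $L'$ by
\[
 \theta_\lambda\theta_\mu=\bq(\lambda,\mu)\,\theta_\mu\theta_\lambda
 \quad(\lambda,\mu\in L),\qquad
 L'=\{\lambda\in L:\bq(\lambda,\cdot)=1\}.
\]
Explicitly, $\bq(\lambda,\mu)$ is the product of the $\kappa_Y$, each raised to the
winding number about $Y$ of a regular parallelogram with sides $\lambda,\mu$. It is
a $W$-invariant alternating bicharacter.

\subsection{Main results}

The first result holds without any genericity assumption.

\begin{thm}[Corollary \ref{cor:prime}, Theorem \ref{thm:centre}]\label{intro:A}
For all values of the parameters, $\HH$ is a prime algebra of Gelfand--Kirillov
dimension $2n$. It satisfies a polynomial identity if and only if $[L:L']$ is
finite. In that case its PI degree is $|W|\,[L:L']^{1/2}$, its centre is a finitely
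generated normal domain of dimension $2n$, and $\HH$ is a finite module over its
centre.
\end{thm}

The GDAHA $\HH_n(u,t)$ is the case where $W=G(\ell,1,n)$ is the wreath product
$\mu_\ell\wr S_n$, with $\ell=2,3,4,6$. Its commutator form is governed by a single
monomial $q$ in the parameters $u$. We recall the definitions in
\S\ref{subsec:gdaha}.

\begin{conv}
A statement holds for \emph{very general} parameters if it holds outside a
countable union of proper Zariski closed subsets.
\end{conv}

\begin{thm}[Theorem \ref{thm:gdaha}]\label{intro:B}
Let $\HH=\HH_n(u,t)$ be a GDAHA of affine type and rank $n\geq2$, with centre $Z$.
\begin{enumerate}
\item The algebra $\HH$ is prime of Gelfand--Kirillov dimension $2n$, and it is PI
if and only if $q$ is a root of unity. If $q$ has order $N$, then $\HH$ has PI degree
$n!(N\ell)^n$ and is a finite $Z$-module.
\item For very general parameters with $q=1$, the algebra $\HH$ is Azumaya, its
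spherical subalgebra is isomorphic to $Z$, and every simple module restricts to the
regular representation of the Ariki--Koike algebra.
\item For very general parameters with $q=1$, the map of Etingof, Gan and Oblomkov
from $\Spec Z$ to the Deligne--Simpson variety is an isomorphism. In particular
$\Spec Z$ is smooth.
\end{enumerate}
\end{thm}

\subsection{Local models}

Our language of local models follows Weelinck's equivariant factorization homology \cite{We}.
There an invariant of a global quotient is prescribed on local models $[\R^n/I]$,
one for each isotropy group that occurs, and is then computed by gluing. We use
local models twice. First, we control the length of paths in the Hecke algebra by
replacing small pieces of them inside local models. Secondly, we restrict a
finite-dimensional module to all the local models, glue the resulting characters,
and constrain them by moving clusters of points from one local model to another. We
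give both gluing arguments directly, so the $\infty$-categorical theorems of
\cite{We} are not needed.

Between these steps lies the main point of the paper. When length is measured with
a polyhedral gauge of irrational slope, leading terms in $\HH$ multiply as they do
in $A$, whatever the parameters $a_{Y,i}$ are. This forces the obstruction to
deforming the centre of $A$ to vanish.

Several other ideas are borrowed. Length filtrations on algebras of this kind appear
in \cite{EOR}, and the view of orbifold Hecke algebras through the symplectic
geometry of cotangent bundles is developed in \cite{HKTY}. The observation that a
Poisson bracket of too low a degree must vanish is from \cite{EG}, as is the use of
trace identities to recognise the regular representation. Our folded paths resemble
the galleries of Gaussent and Littelmann \cite{GL}.

\subsection{Organisation}

Section \ref{sec:local} is preparatory. It introduces Hecke categories and attaches
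a degree function to every $W$-invariant gauge.

In Section \ref{sec:leading} we choose the gauge and compute leading terms. This
proves that $\HH$ is prime and bounds its centre from above.

In Section \ref{sec:centre} we show that the bound is attained, and deduce Theorem
\ref{intro:A}.

Section \ref{sec:gdaha} treats GDAHA. The local characters are glued in
\S\ref{subsec:characters}, and Theorem \ref{intro:B} is completed in
\S\ref{subsec:ds}.

\section{Hecke categories and local models}\label{sec:local}

In this section we express paths in terms of straight segments, with control on
their length. We do this in the local models and in the global quotient by one
induction.

\begin{conv}
Here $G$ is either $L\rtimes W$ or a finite group of affine unitary transformations
of $V$. The parameters in \eqref{eq:hecke} lie in a commutative $\C$-algebra $R$,
with $\kappa_Y\in R^\times$. Unless we say otherwise, paths are piecewise linear and
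lie in $V^\circ$.
\end{conv}

\begin{nota}
We write $\bar g$ for the linear part of $g\in G$, $G_p$ for the stabiliser of
$p\in V$, and $[x,y]$ for the straight segment from $x$ to $y$.
\end{nota}

\subsection{Hecke categories}

\begin{defn}
For a $G$-invariant open set $U\subset V$, the \emph{Hecke category} $\cH[U/G]$ is
the $R$-linearisation of the fundamental groupoid of $(U\cap V^\circ)/G$, modulo the
relations \eqref{eq:hecke} for the mirrors meeting $U$. We write $\cH(x,y)$ for the
morphisms in $\cH[V/G]$ between the images of $x,y\in V^\circ$.
\end{defn}

Thus $\cH(x,y)$ is spanned by paths from $x$ to points of $Gy$, and a path is
identified with its $G$-translates. We compose from left to right, translating the
second path so that it starts where the first one ends. Every path is invertible,
and $\HH=\cH(x,x)$ when $R=\C$.

For $p\in V$ choose a ball $B$ about $p$ that is disjoint from $gB$ for all
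$g\notin G_p$. We call $[B/G_p]$ the \emph{local model} at $p$. The equivariant
embedding $G\times_{G_p}B\to V$ induces a functor $\cH[B/G_p]\to\cH[V/G]$, and
radial contraction shows that $\cH[B/G_p]$ is equivalent to $\cH[V/G_p]$.

\begin{defn}
A \emph{gauge} is a convex, positively homogeneous function $\|\cdot\|$ on $V$ which
is positive away from $0$ and invariant under all $\bar g$. It need not be
symmetric. It is \emph{strict} if $\|v+v'\|<\|v\|+\|v'\|$ whenever $v,v'$ do not lie
on a common ray from $0$. The \emph{length} $\|\gamma\|$ of a path is the sum of the
gauges of its edge vectors.

A pair $(x,y)$ is \emph{generic} if all the segments $[x,gy]$, $g\in G$, lie in
$V^\circ$.
\end{defn}

The complement of $V^\circ$ is a locally finite union of affine subspaces of real
codimension at least two. So for any regular $x$, the pair $(x,y)$ is generic for
almost every $y$.

\subsection{From local models to the global quotient}

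\begin{prop}\label{prop:straighten}
Let $(x,y)$ be generic and let $\|\cdot\|$ be a gauge. In $\cH(x,y)$ every path
$\gamma$ is a linear combination of segments $[x,gy]$ of length at most
$\|\gamma\|$.
\end{prop}

Call a finite group \emph{spanned} if, for each of its generic pairs $(x,y)$, the
segments span $\cH(x,y)$. This notion does not involve a gauge.

\begin{lem}\label{lem:locality}
Let $(x,y)$ be generic, let $\|\cdot\|$ be strict, and let $0<r_0\leq\infty$. Suppose
that $G_p$ is spanned whenever $\|p-x\|+\|gy-p\|<r_0$ for some $g\in G$. Then
Proposition \ref{prop:straighten} holds for paths of length less than $r_0$.
\end{lem}

\begin{proof}
Call a path \emph{bad} if the proposition fails for it, and suppose that the infimum
$r$ of the lengths of bad paths is less than $r_0$. Very short paths are homotopic
to segments, so $r>0$. Choose bad paths $\gamma_i\colon[0,1]\to V^\circ$ of constant
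speeds $r_i\to r$. By the Arzel\`a--Ascoli theorem we may assume that they converge
uniformly to a curve $\gamma$ in $V$ from $x$ to $Gy$, which satisfies
$\|\gamma(t)-\gamma(s)\|\leq r(t-s)$ for $s<t$.

Fix $0<t_0<1$ and let $[B/G_p]$ be the local model at $p=\gamma(t_0)$. Take
$s<t_0<t$ with $\gamma([s,t])\subset B$. We claim that
$\|g\gamma(t)-\gamma(s)\|\geq r(t-s)$ for some $g\in G_p$. Suppose not. Move the
endpoint of $\gamma_i|_{[s,t]}$ slightly to obtain a generic pair for $G_p$, expand
in segments, and move the endpoint back. As $G_p$ is spanned, this writes
$\gamma_i|_{[s,t]}$ as a combination of paths in $B$ of length less than
$r(t-s)-\ep$, for a fixed $\ep>0$ and all large $i$. Substituting in $\gamma_i$, we
write it as a combination of paths of length less than $r$. None of these is bad, so
neither is $\gamma_i$. This contradiction proves the claim.

Since $g$ fixes $p$ and the gauge is strict, the claim gives
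\begin{equation}\label{eq:unfold}
 \frac{p-\gamma(s)}{t_0-s}=\bar g\,\frac{\gamma(t)-p}{t-t_0},
\end{equation}
and this vector has gauge $r$. Near $x$ all stabilisers are trivial, so $\gamma$
begins as a line $\sigma(t)=x+tv$ with $\|v\|=r$. If $\gamma(t)$ and $\sigma(t)$ have
the same image in $V/G$ for $t\leq t_0$, then by \eqref{eq:unfold} the same is true
slightly beyond $t_0$. Hence it is true on $[0,1]$. So $\sigma$ is one of the
segments $[x,gy]$. It is regular, and $\gamma=\sigma$ by unique path lifting. For
large $i$ the path $\gamma_i$ is then homotopic to $\sigma$, whose length is
$r\leq r_i$. So $\gamma_i$ is not bad, a contradiction.
\end{proof}

\begin{lem}\label{lem:finite}
Every finite group $G$ is spanned.
\end{lem}

\begin{proof}
We use induction on $|G|$, the trivial group being clear. Projecting along the fixed
subspace of $G$, we may assume that $G$ is linear and fixes only $0$. If
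$\dim_\C V=1$, the segments turn about $0$ through $|G|$ consecutive angles in
$(-\pi,\pi)$. They therefore have the form $\gamma T^i$ with $0\leq i<|G|$, and they
span because $\kappa$ is invertible.

Let $\dim_\C V\geq2$. Use the Euclidean gauge $|\cdot|$ and fix $x$. For a generic
pair $(x,y)$ let $S(y)\subset\cH(x,y)$ be the span of the segments. Every point other
than $0$ has a smaller stabiliser than $G$. So by induction and Lemma
\ref{lem:locality}, $S(y)$ contains every path of length less than $|x|+|y|$.

Call a regular point $y_0$ \emph{admissible} if $Gy_0$ misses the ray $\R_{<0}x$,
that is, if $|gy_0-x|<|x|+|y_0|$ for all $g$. If $y,y'$ are sufficiently close to an
admissible point and form generic pairs with $x$, then each path $[x,gy][y,y']$ has
length less than $|x|+|y'|$. Hence $S(y)[y,y']\subset S(y')$. The inadmissible points
lie on finitely many rays, which have real codimension at least three. So every path
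from $y$ to $Gy$ is homotopic to a chain of such short steps, and
$S(y)\cH(y,y)\subset S(y)$. Since $S(y)$ contains the invertible element $[x,y]$, it
equals $\cH(x,y)$.
\end{proof}

\begin{rmk}
For complex reflection groups, finite generation by $|G|$ elements is part of the
known freeness theorem conjectured in \cite{BMR}. What we need is that the generators
are segments.
\end{rmk}

\begin{proof}[Proof of Proposition \ref{prop:straighten}]
For strict gauges combine Lemmas \ref{lem:locality} and \ref{lem:finite}. In general
apply this to the strict gauge $\|\cdot\|+\ep|\cdot|$, and let $\ep\to0$. Only
finitely many segments have length below a given bound, so the result follows.
\end{proof}

\subsection{Degrees}

From now on $G=L\rtimes W$. Given a gauge, let $\deg a$ be the infimum of those $r$
for which $a\in\cH(x,y)$ is a combination of paths of length at most $r$, with
$\deg0=-\infty$. Clearly $\deg(ab)\leq\deg a+\deg b$. Subscripts $\leq r$ and $<r$
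refer to degree.

\begin{prop}\label{prop:degree}
\begin{enumerate}
\item If $(x,y)$ is generic, the segments form an $R$-basis of $\cH(x,y)$, and
$\deg\sum c_g[x,gy]=\max\{\|gy-x\|:c_g\neq0\}$.
\item Let $x,y$ be any regular points and let $r\in\R$. Then $\cH(x,y)_{\leq r}$ is a
direct summand of $\cH(x,y)$. It has a basis, independent of $R$ and of the
parameters, consisting of one path $\beta_g$ from $x$ to $gy$ for each $g$ with
$\|gy-x\|\leq r$. The $\beta_g$ with $\|gy-x\|<r$ form a basis of $\cH(x,y)_{<r}$, and
$\beta_g=[x,gy]$ whenever this segment is regular.
\end{enumerate}
\end{prop}

\begin{proof}
For linear independence in (1) it suffices, by base change, to take
$R=\C[\kappa^{\pm1},a]$. Embed this ring in $\C[[\tau]]$ by letting the roots of
\eqref{eq:hecke} be $e^{2\pi ij/n_Y}e^{\tau_{Y,j}}$. We use \cite[Theorem 3.7]{Et}: if
a finite group acts faithfully on a connected complex manifold $X$ with
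$\pi_2(X)\otimes\mathbb Q=0$, then the completed Hecke algebra over $\C[[\tau]]$ is a
flat formal deformation of the group algebra of the orbifold fundamental group. Take
$X=V/L$. At $\tau=0$ the segments become distinct elements of $G$, so they are
independent. The rest of (1) is Proposition \ref{prop:straighten}.

For (2), choose $\delta>0$ so that no number $\|gy-x\|$ lies in $(r,r+4\delta]$.
Choose $y'$ in a regular ball about $y$, with $(x,y')$ generic and
$\|\pm(y'-y)\|<\delta$. Put $\beta_g=[x,gy'][y',y]$. These paths form a basis of
$\cH(x,y)$. Those with $\|gy-x\|\leq r$ have length at most $r+2\delta$. Conversely,
if $\deg a\leq r+2\delta$ then $\deg(a[y,y'])<r+3\delta$, so by (1) only these paths
occur in $a$. Thus they span $\cH(x,y)_{\leq r+2\delta}$. A point $y'$ chosen for a
smaller $\delta$ also serves for the given one. So this module does not depend on
$\delta$, and it equals $\cH(x,y)_{\leq r}$. The same argument shows that the
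filtration only jumps at the numbers $\|gy-x\|$. The remaining assertions hold once
$y'$ is close enough to $y$.
\end{proof}

\begin{nota}
If $a$ and $b$ are combinations of paths of length $r$, or have degree $r$, then
$a\equiv b$ means that $\deg(a-b)<r$.
\end{nota}

\section{Leading terms}\label{sec:leading}

In this section we fix a polyhedral gauge for which leading terms do not depend on
the parameters $a_{Y,i}$. We then find the possible leading terms of central
elements.

\subsection{Forward paths}

Choose a real linear form $\xi$ on $V$ which is injective on $L$ and whose $W$-orbit
spans the real dual of $V$. Almost every form will do. Indeed, either $V$ is
irreducible over $\R$, or $V=U\oplus U$ with $U$ absolutely irreducible and
$\dim U=n\geq2$. In both cases the dual is a cyclic $\R W$-module. Put
\[
 \|v\|=\max_{w\in W}\xi(wv),\qquad C=\{v\in V:\|v\|=\xi(v)\}.
\]
Since $\sum_w\xi\circ w=0$, this is a gauge. We use it throughout Sections
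\ref{sec:leading} and \ref{sec:centre}.

The forms $\xi\circ w$ are distinct, because $\xi$ is injective on $L$. So $C$ is a
closed convex cone with non-empty interior $C^\circ$, and the \emph{chambers} $wC$
cover $V$ and have disjoint interiors. We have $\|v+v'\|=\|v\|+\|v'\|$ if and only if
$v$ and $v'$ lie in a common chamber. Each $W$-orbit in $L$ meets $C$ in exactly one
point.

\begin{defn}
A path from $p$ to $p'$ is \emph{forward} if its edge vectors lie in $C$ and
$p'-p\in C^\circ$. Its length is then $\xi(p'-p)$.
\end{defn}

Forward paths lead from any regular point to any regular orbit.

\begin{lem}\label{lem:forward}
\begin{enumerate}
\item If two consecutive edges of a path $\gamma$ lie in no common chamber, then
$\deg\gamma<\|\gamma\|$.
\item If $\gamma,\gamma'$ are forward paths from $p$ to $p'$, then
$\gamma\equiv\prod_Y\kappa_Y^{m_Y}\gamma'$, where $m_Y$ is the winding number of
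$\gamma\gamma'^{-1}$ about $Y$.
\item If $\gamma$ is forward and $0\neq c\in R$, then $\deg(c\gamma)=\|\gamma\|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut the corner inside a small regular ball.

For (2), deform both paths slightly towards the straight segment, so that all edges
lie in $C^\circ$. After subdividing, they have the same number of edges, and short
first and last edges. The polygonal paths in $V$ from $p$ to $p'$ with this number of
edges, all in $C^\circ$, form a convex open set and all have the same length. Join
$\gamma$ to $\gamma'$ by a family in general position in this set. The family leaves
$V^\circ$ finitely often. Each time, one edge crosses a mirror $Y$ transversally at a
point $o$ with stabiliser $G_Y$.

It suffices to compare the paths $\gamma_-$ and $\gamma_+$ on the two sides of such a
crossing, which turn about $Y$ through $-\pi$ and $\pi$ near $o$. Inserting $T_Y^i$
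into $\gamma_-$ near $o$ gives $\gamma_+$ when $i=n_Y$. Let $v\in C^\circ$ be the
direction of the edge at $o$. For $0<i<n_Y$ the insertion turns through
$2\pi i/n_Y-\pi\in(-\pi,\pi)$. It is therefore homotopic to the path that follows the
singular path to $o-\ep v$, takes the chord to $o+\ep\bar s_Y^{\,i}v$, and continues
along the rotated singular path. This is strictly shorter, since $v$ and
$\bar s_Y^{\,i}v$ lie in the interiors of different chambers. So \eqref{eq:hecke}
gives $\gamma_+\equiv\kappa_Y\gamma_-$.

For (3), prolong $\gamma$ by a forward segment $[p',p'']$ with $(p,p'')$ generic. By
(2) and Proposition \ref{prop:degree}, the element $c\gamma[p',p'']$ has degree
$\xi(p''-p)$. Subadditivity gives $\deg(c\gamma)\geq\xi(p'-p)$.
\end{proof}

\begin{defn}
A regular point $x$ is \emph{good} if the segments $[x,x+\nu]$, $\nu\in L$, are
regular and the numbers $\xi(wx)$, $w\in W$, are distinct modulo $\xi(L)$. A generic
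pair $(x,y)$ is \emph{good} if $x$ is good and the $|W|^2$ numbers $\xi(w'y-wx)$ are
distinct modulo $\xi(L)$.
\end{defn}

Almost every point $x$ is good, and then $(x,y)$ is good for almost every $y$. These
conditions are $G$-invariant. Proposition \ref{prop:degree} has two consequences that
we use repeatedly.

If $(x,y)$ is good, the segments have distinct lengths and lie in the interiors of
chambers. So every non-zero $a\in\cH(x,y)$ satisfies
\begin{equation}\label{eq:lead}
 a\equiv c\,[p,p'],\qquad c\neq0,\quad p\in Gx,\quad p'\in Gy,\quad
 [p,p']\text{ forward}.
\end{equation}
If $x$ is good, then $\|gx-x\|\in\xi(L)$ only for $g\in L$. So for
$\lambda\in C\cap L$,
\begin{equation}\label{eq:graded}
 \cH(x,x)_{\leq\xi(\lambda)}/\cH(x,x)_{<\xi(\lambda)}
 \quad\text{has the basis}\quad [x,x+\nu],\ \nu\in W\lambda.
\end{equation}

For the rest of this section $R=\C$.

\begin{cor}\label{cor:prime}
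The algebra $\HH$ is prime and has Gelfand--Kirillov dimension $2n$.
\end{cor}

\begin{proof}
Let $(x,y)$ be good and let $a,b\in\cH(x,y)$ be non-zero, with leading segments
$[p_1,p_1']$ and $[p_2,p_2']$ as in \eqref{eq:lead}. Choose a forward path $\beta$
from $p_1'$ to a point of $p_2+L$. Modulo lower degree, $a\beta b$ is a non-zero
multiple of a forward path. So $a\beta b\neq0$, and $\HH$ is prime.

We have $\dim\HH_{\leq r}=O(r^{2n})$, so the dimension is at most $2n$. Choose
linearly independent $\mu_1,\dots,\mu_{2n}\in C^\circ\cap L$. The ordered monomials in
the elements $[x,x+\mu_i]$ have distinct degrees by Lemma \ref{lem:forward}(3). This
gives the opposite inequality.
\end{proof}

\subsection{Central elements}

Let $Z$ be the centre of $\HH$. Transporting $z\in Z$ along any path gives elements
$z(x)\in\cH(x,x)$ with $z(x)a=az(y)$ for all $a\in\cH(x,y)$.

\begin{prop}\label{prop:upper}
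Let $z,z'\in Z$ be non-zero.
\begin{enumerate}
\item The degree of $z(x)$ is the same at all good points $x$. We denote it $\deg z$.
\item We have $\deg z=\xi(\lambda)$ for some $\lambda\in C\cap L'$, and
$\dim Z_{\leq\xi(\lambda)}/Z_{<\xi(\lambda)}=1$.
\item If $\beta$ is a forward path starting at a good point, then
$\deg(z\beta)=\deg z+\|\beta\|$. Moreover $\deg(zz')=\deg z+\deg z'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x,x'$ be good. Choose $y_i\to x$ with $(x,y_i)$ good. By \eqref{eq:lead},
$z(x)[x,y_i]\equiv c_i[p_i,g_iy_i]$ with a forward segment on the right. Passing to a
subsequence, we may assume that $\bar g_i=w$ is constant. Choose a path $\beta$ from
$x$ to $Gx'$ with edges in $w^{-1}C^\circ$, and let $\beta_i$ be obtained by moving
its initial point to $y_i$. For large $i$ we have $\beta=[x,y_i]\beta_i$ in
$\cH(x,x')$, and $[p_i,g_iy_i]\beta_i$ is forward. Hence
\[
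 \deg(z(x)\beta)=\deg(z(x)[x,y_i])+\|\beta_i\|\longrightarrow\deg z(x)+\|\beta\|.
\]
But $z(x)\beta=\beta z(x')$ has degree at most $\|\beta\|+\deg z(x')$. By symmetry,
(1) follows.

If $g\notin L$, the function $x\mapsto\|gx-x\|$ is piecewise affine with no constant
piece. So there is a good $x$ at which none of these functions takes the value
$\deg z$. By Proposition \ref{prop:degree} we conclude that $\deg z=\xi(\lambda)$ with
$\lambda\in C\cap L$.

Now let $x$ be any good point. By \eqref{eq:graded}, for $p\in Gx$ we can write
\[
 z(p)\equiv\sum_{\nu\in W\lambda}c_\nu(p)\,[p,p+\nu],\qquad
 c_{\bar g\nu}(gp)=c_\nu(p).
\]
The function $c=c_\lambda$ on $Gx$ determines all the coefficients. It is
$L$-periodic and not identically zero. Let $\beta$ be a forward path starting at $p$.
We may perturb it so that its edges lie in $C^\circ$. As $\lambda$ is the only point
of $W\lambda$ in $C$, Lemma \ref{lem:forward}(1) gives
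\begin{equation}\label{eq:act}
 z\beta\equiv c(p)\,[p,p+\lambda]\,\beta.
\end{equation}
If $\beta$ ends at $p'\in Gx$, then likewise
$\beta z\equiv c(p')\,\beta\,[p',p'+\lambda]$. By Lemma \ref{lem:forward}(2) and (3),
$c(p')$ is $c(p)$ times a non-zero constant that does not depend on $z$. Thus $c$
vanishes nowhere and is determined by $c(x)$. For $p'=p+\mu$ with
$\mu\in C^\circ\cap L$, the constant is $\bq(\lambda,\mu)$, so this number is $1$.
These $\mu$ generate $L$. Hence $\lambda\in L'$, which proves (2).

The right side of \eqref{eq:act} is a non-zero multiple of a forward path. This gives
the first assertion of (3). Applying \eqref{eq:act} twice gives the second.
\end{proof}

\begin{cor}\label{cor:independent}
For every integer $s\leq|W|^2[L:L']$, the algebra $\HH$ contains $s$ elements that are
linearly independent over $Z$.
\end{cor}

\begin{proof}
Fix a good pair $(x,y)$. For each $w,w'\in W$ and each coset of $L'$ in $L$, choose a
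forward path from $wx$ to $w'y+\mu$, with $\mu$ in that coset. The lengths of these
paths are distinct modulo $\xi(L')$. By Proposition \ref{prop:upper} they are
$Z$-independent in $\cH(x,y)\cong\HH$.
\end{proof}

\section{The centre}\label{sec:centre}

In this section we show that every degree allowed by Proposition \ref{prop:upper}
occurs when $L'$ has finite index. We fix a good base point $x$.

\begin{thm}\label{thm:centre}
The algebra $\HH$ is PI if and only if $[L:L']<\infty$. In that case the following
hold.
\begin{enumerate}
\item The centre $Z$ has a basis $\{z_\lambda:\lambda\in C\cap L'\}$ with
$\deg z_\lambda=\xi(\lambda)$.
\item The PI degree of $\HH$ is $|W|\,[L:L']^{1/2}$.
\item The centre is a finitely generated normal domain of dimension $2n$, and $\HH$ is
a finite $Z$-module.
\end{enumerate}
\end{thm}

We will deform the centre of $A$ one order at a time. In \S\ref{subsec:twisted} and
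\S\ref{subsec:lifting} we assume that $[L:L']<\infty$.

\subsection{The twisted group algebra}\label{subsec:twisted}

In $A$, paths with the same endpoints are proportional. So by Proposition
\ref{prop:degree}, the degree of $\sum b_g\theta_g$ is the maximum of $\|gx-x\|$ over
its support.

Let $\cO\subset A$ be the span of the $\theta_\lambda$ with $\lambda\in L'$. It is
commutative, and we normalise so that $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$
on $L'$. Thus $\cO$ is the coordinate ring of a torus of dimension $2n$. The group $G$
acts on $A$ by conjugation, and it acts on $\cO$ through $W$. Elements of
$G\setminus L$ have infinite conjugacy classes, so the centre of $A$ is $Z_0=\cO^W$.

\begin{lem}\label{lem:orbitsums}
The elements $m_\lambda=\sum_{w\in W}\theta_w\theta_\lambda\theta_w^{-1}$ with
$\lambda\in C\cap L'$ form a basis of $Z_0$, and $\deg m_\lambda=\xi(\lambda)$.
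\end{lem}

\begin{proof}
It suffices to show that $\theta_w$ commutes with $\theta_\lambda$ when
$w\lambda=\lambda$. A fixed subspace of an element of $G$ either contains $V^w$ or
meets it in real codimension at least two. So for general $o\in V^w$, the segment
$[o,o+\lambda]$ meets only fixed subspaces that contain $V^w$. Take a small regular
path near $o$ from a point $x'$ to $wx'$, and translate it by $t\lambda$ for
$0\leq t\leq1$. It stays regular. This homotopy shows that the path commutes with
$[x',x'+\lambda]$.
\end{proof}

\begin{lem}\label{lem:bracket}
Let $\{\cdot,\cdot\}$ be an alternating biderivation of $Z_0$. If
$\deg\{m_\lambda,m_{\lambda'}\}<\xi(\lambda+\lambda')$ for all
$\lambda,\lambda'\in C^\circ\cap L'$, then $\{\cdot,\cdot\}=0$.
\end{lem}

\begin{proof}
For $w\neq1$ the lattice $(w-1)L'$ has rank at least two. So $W$ acts freely on
$\Spec\cO$ outside a subset of codimension at least two. The biderivation pulls back
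to a $W$-invariant bivector field on the free locus, and this extends to the whole
torus. Thus
\[
 \{\theta_\nu,\theta_{\nu'}\}=\sum_{\mu\in L'}\pi_\mu(\nu,\nu')\,
 \theta_{\mu+\nu+\nu'}
\]
for alternating bilinear forms $\pi_\mu$ on $L'$. The set of $\mu$ with
$\pi_\mu\neq0$ is finite and $W$-stable. If it is non-empty, let $\mu$ be the element
at which $\xi$ is largest. Then $\xi(\mu)=\|\mu\|\geq0$. Choose
$\lambda,\lambda'\in C^\circ\cap L'$ with $\pi_\mu(\lambda,\lambda')\neq0$. By
maximality of $\xi(\mu)$, $\xi(\lambda)$ and $\xi(\lambda')$, the coefficient of
$\theta_{\mu+\lambda+\lambda'}$ in $\{m_\lambda,m_{\lambda'}\}$ is
$\pi_\mu(\lambda,\lambda')$. This term has degree at least $\xi(\lambda+\lambda')$,
contrary to the hypothesis.
\end{proof}

\begin{lem}\label{lem:inner}
Let $D$ be a derivation of $A$ which vanishes on $Z_0$ and satisfies
$\deg D(a)\leq r+\deg a$ for all $a$. Then $D=[b,\cdot]$ for some $b\in A_{\leq r}$.
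\end{lem}

\begin{proof}
The map $g\mapsto D(\theta_g)\theta_g^{-1}$ is a $1$-cocycle for the conjugation
action, and $D$ is inner if and only if it is a coboundary. As $W$ is finite, we may
test this after restriction to $L$. The $L$-module $A$ is a direct sum, over the
$L$-conjugacy classes of elements $g\in G$, of modules induced from characters $\psi$
of the fixed lattices $L^{\bar g}$. By Poincar\'e duality for $L$ and Shapiro's lemma,
such a summand has $H^1\cong H_{2n-1}(L^{\bar g},\psi)$. This vanishes if
$\bar g\neq1$, since the rank of $L^{\bar g}$ is then at most $2n-2$. If $g\in L$, it
vanishes unless $\psi$ is trivial, that is, unless $g\in L'$. Therefore
$H^1(L,A)=\mathrm{Hom}(L,\cO)$.

After subtracting an inner derivation we thus have
$D(\theta_\mu)=\phi(\mu)\theta_\mu$ for all $\mu\in L$, with
$\phi\in\mathrm{Hom}(L,\cO)$. This restricts to a derivation of $\cO$ that kills
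$Z_0$. The domain $\cO$ is integral over $Z_0$, so the restriction is zero. Hence
$\phi$ vanishes on $L'$, and so on $L$. This shows that the original $D$ is inner.

Write $D=[b,\cdot]$, and let $b_L$ be the part of $b$ supported on $L$. The group $G$
acts on the span of the $\theta_\mu$, $\mu\in L$, through the finite group $G/L'$.
Subtracting a central element, we may assume that the average of $b_L$ is zero.
Suppose that $b\neq0$, and choose $g$ in its support with $\|gx-x\|=\deg b$. Let $C_1$
be a chamber containing $gx-x$, and put
$\Sigma=\{g'\in G:\bar g(g'x-x)\in C_1\}$. For $g'\in\Sigma$ we have
$\deg\theta_{gg'}=\deg b+\deg\theta_{g'}$.

The set $\Sigma$ meets each coset of $L'$ in a set of positive density. The elements
that conjugate a given non-translation to $g$ have density zero. So we can choose
representatives $g'\in\Sigma$ of $G/L'$, none of which conjugates a non-translation in
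the support of $b$ to $g$. The coefficients of $\theta_g$ in the elements
$\theta_{g'}b\,\theta_{g'}^{-1}$ then have average zero. Hence for one of them
$\theta_g$ occurs in $b-\theta_{g'}b\,\theta_{g'}^{-1}$, and so $\theta_{gg'}$ occurs
in $D(\theta_{g'})$. This gives $\deg b\leq r$.
\end{proof}

\subsection{Lifting central elements}\label{subsec:lifting}

Let $\HH_\hbar$ be the Hecke algebra over $R=\C[\hbar]$ with parameters $\kappa_Y$ and
$\hbar a_{Y,i}$. It specialises to $A$ at $\hbar=0$ and to $\HH$ at $\hbar=1$. By
Proposition \ref{prop:degree}, each $(\HH_\hbar)_{\leq r}$ is a free direct summand
and is compatible with specialisation.

\begin{prop}\label{prop:lift}
For every $j\geq1$, each $z\in(Z_0)_{\leq r}$ has a lift
$\tilde z\in(\HH_\hbar)_{\leq r}$ which is central modulo $\hbar^j$.
\end{prop}

\begin{proof}
For $j=1$ any lift will do. Assume the statement for $j$ and for all $r$. For such a
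lift $\tilde z$, the formula
\[
 D_{\tilde z}(a)=\hbar^{-j}[\tilde z,\tilde a]\bmod\hbar
\]
defines a derivation of $A$, where $\tilde a$ is any lift of $a$. We can choose
$\tilde a$ of the same degree as $a$, so $\deg D_{\tilde z}(a)\leq r+\deg a$. For
$z,z'\in Z_0$ put
\[
 \{z,z'\}=D_{\tilde z}(z')=-D_{\tilde z'}(z).
\]
The two expressions show that this is independent of the lifts. Derivations preserve
the centre, so it is an alternating biderivation of $Z_0$.

Take $z=m_\lambda$ and $z'=m_{\lambda'}$ with $\lambda,\lambda'\in C^\circ\cap L'$. By
\eqref{eq:graded}, modulo lower degree their lifts are $\C[\hbar]$-linear combinations
of the segments $[x,x+w\lambda]$ and $[x,x+w'\lambda']$ respectively. If $w\neq w'$,
the products of these two segments in either order have degree less than
$\xi(\lambda+\lambda')$, by Lemma \ref{lem:forward}(1). If $w=w'$, the two products are
translates of forward paths. They agree modulo lower degree by Lemma
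\ref{lem:forward}(2), since $\bq(w\lambda,w\lambda')=1$. Hence
$\deg[\tilde z,\tilde z']<\xi(\lambda+\lambda')$.

Lemma \ref{lem:bracket} now shows that the bracket vanishes. So for every
$z\in(Z_0)_{\leq r}$ the derivation $D_{\tilde z}$ kills $Z_0$. By Lemma
\ref{lem:inner} it equals $[b,\cdot]$ with $\deg b\leq r$. If
$\tilde b\in(\HH_\hbar)_{\leq r}$ lifts $b$, then $\tilde z-\hbar^j\tilde b$ is central
modulo $\hbar^{j+1}$.
\end{proof}

\subsection{The proof of the main theorem}

We use the following standard facts about a finitely generated prime PI algebra $P$
over $\C$, with centre $Z_P$ and field of fractions $K$ of $Z_P$; see
\cite[\S13.6, \S13.9]{MR}. By Posner's theorem $P\otimes_{Z_P}K$ is a
finite-dimensional central simple $K$-algebra. Let $T\subset K$ be the algebra
generated by the reduced traces of elements of $P$. Then $T$ is finitely generated,
$TP$ is a finite $T$-module, and $cTP\subset P$ for some non-zero $c\in Z_P$.

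\begin{proof}[Proof of Theorem \ref{thm:centre}]
If $[L:L']=\infty$, then $\HH$ has infinite rank over $Z$ by Corollary
\ref{cor:independent}. It is prime, so by Posner's theorem it is not PI. Assume from
now on that $[L:L']<\infty$.

(1) Taking commutators with finitely many generators defines a map from
$(\HH_\hbar)_{\leq r}$ to a finite free $\C[\hbar]$-module. After any specialisation,
its kernel consists of the central elements of degree at most $r$. Proposition
\ref{prop:lift} says that each vector in the kernel at $\hbar=0$ lifts to the kernel
modulo every power of $\hbar$. By the Smith normal form, the kernel at $\hbar=0$ then
has the generic dimension. The kernel at $\hbar=1$ is at least as large. Thus
\[
 \dim Z_{\leq r}\geq\dim(Z_0)_{\leq r}=\#\{\lambda\in C\cap L':\xi(\lambda)\leq r\}.
\]
Together with Proposition \ref{prop:upper}(2), this proves (1).

(2) Let $v(r)$ be the number of $\lambda\in L$ with $\|\lambda\|\leq r$, which is
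asymptotic to a positive multiple of $r^{2n}$. Then
\[
 \dim\HH_{\leq r}\sim|W|\,v(r),\qquad
 \dim Z_{\leq r}\sim\frac{v(r)}{|W|\,[L:L']}.
\]
If $s$ elements of $\HH_{\leq r_1}$ are independent over $Z$, then
$s\dim Z_{\leq r}\leq\dim\HH_{\leq r+r_1}$. So $s\leq|W|^2[L:L']$. By Corollary
\ref{cor:independent}, the algebra $\HH\otimes_ZK$ has exactly this dimension over the
field of fractions $K$ of $Z$. It is prime, contains $\HH$ and has centre $K$. So it is
central simple, and (2) follows.

(3) We claim that if $f\in K$ and $0\neq c\in Z$ satisfy $cf^i\in Z$ for all $i\geq0$,
then $f\in Z$. By Proposition \ref{prop:upper}(3), degree extends additively to
$K^\times$. Write $\deg f=\xi(\mu)$ and $\deg c=\xi(\lambda)$ with $\mu,\lambda\in L'$.
Then $\lambda+i\mu\in C$ for all $i$, so $\mu\in C$. The graded pieces of $Z$ are
one-dimensional, so $f-\alpha z_\mu$ has smaller degree than $f$ for a suitable
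$\alpha\in\C$. This element again satisfies the hypothesis of the claim. Since
$\xi(C\cap L')$ has finitely many elements below any bound, we reach $0$ after finitely
many steps. The claim follows.

In particular $Z$ is normal. The claim also applies to each element $f$ of the trace
algebra $T$, because $cf^i\in\HH\cap K=Z$ for suitable $c$. Hence $T\subset Z$, and
$\HH=T\HH$ is a finite module over the finitely generated algebra $T$. So $Z$ is
finitely generated and $\HH$ is a finite $Z$-module. The dimension of $Z$ is $2n$ by
Corollary \ref{cor:prime}.
\end{proof}

\section{Generalised double affine Hecke algebras}\label{sec:gdaha}

In this section we specialise to wreath products and prove Theorem \ref{intro:B}. Its
first part follows at once from Theorem \ref{intro:A}. For the other parts we return to
the local models.

\subsection{The algebras and the varieties}\label{subsec:gdaha}

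Let $(d_1,\dots,d_m)$ be one of $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, and put
$\ell=d_m$. Note that $\sum_k1/d_k=m-2$. Let $\Lambda\subset\C$ be a lattice stable
under $\mu_\ell$, and put $\Gamma=\Lambda\rtimes\mu_\ell$. The orbifold $[\C/\Gamma]$ is
a sphere with cone points $o_1,\dots,o_m$ of orders $d_1,\dots,d_m$, where $o_m$ is the
image of $0$.

Let $n\geq2$, $L=\Lambda^n$ and $W=G(\ell,1,n)$, so that $G=\Gamma\wr S_n$. Then
$V^\circ/G$ is the space of $n$ unordered points in the sphere punctured at the $o_k$.
We call these points \emph{strands}. The GDAHA $\HH=\HH_n(u,t)$ is the quotient of the
group algebra of this braid group by
\[
 \prod_{i=1}^{d_k}(U_k-u_{ki})=0,\qquad (T-t)(T+t^{-1})=0,
\]
where $U_k$ takes one strand around $o_k$ and $T$ is a half twist of two strands
\cite[\S3.2]{EGO}. The parameters $u_{ki}$ and $t$ lie in $\C^\times$. These are the
relations \eqref{eq:hecke}. We put
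\[
 q=\prod_{k,i}u_{ki}^{-\ell/d_k}.
\]
The \emph{group point} is $u_{ki}=\exp(2\pi\sqrt{-1}\,i/d_k)$, $t=1$. There $q=1$ and
$\HH=\C G$.

The braids of $j$ strands in a disc about $o_m$ generate the Ariki--Koike algebra
$\KK_j$ of $G(\ell,1,j)$. Its \emph{trivial character} is $U_m\mapsto u_{m\ell}$,
$T\mapsto t$. When $\KK_n$ is semisimple we write $\ee$ for the corresponding
idempotent, and call $\ee\HH\ee$ the \emph{spherical subalgebra}.

Fix a disc about $o_m$ containing all the strands but the last. Let $X_k$, for $k<m$,
take the last strand around $o_k$, and let $X_m$ take it around the disc, in such a way
that $X_1\cdots X_m=1$. These elements commute with $\KK_{n-1}$. So for any $\HH$-module
$M$ they act on the subspace $M'$ where $\KK_{n-1}$ acts by its trivial character.

\begin{defn}
The \emph{Deligne--Simpson variety} $\cM$ is the affine quotient, by simultaneous
conjugation, of the variety of tuples $(X_1,\dots,X_m)$ of semisimple elements of
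$GL_{n\ell}(\C)$ with product $1$ and the following eigenvalues.
\begin{enumerate}
\item For $k<m$, each $u_{ki}$ is an eigenvalue of $X_k$ with multiplicity $n\ell/d_k$.
\item The eigenvalues of $X_m$ are $u_{mi}$ with multiplicity $n$ for each $i<\ell$,
$u_{m\ell}t^{-2}$ with multiplicity $n-1$, and $u_{m\ell}t^{2(n-1)}$ with multiplicity
one.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:gdaha}
\begin{enumerate}
\item For all $(u,t)$, the algebra $\HH$ is prime of Gelfand--Kirillov dimension $2n$.
It is PI if and only if $q$ is a root of unity. If $q$ has order $N$, then $\HH$ has PI
degree $n!(N\ell)^n$ and is a finite module over its centre $Z$.
\end{enumerate}
For very general $(u,t)$ with $q=1$, the following also hold.
\begin{enumerate}
\setcounter{enumi}{1}
\item The algebra $\HH$ is Azumaya, every simple module restricts to the regular
representation of $\KK_n$, and $z\mapsto z\ee$ is an isomorphism $Z\to\ee\HH\ee$.
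\item The assignment $M\mapsto(X_1,\dots,X_m)|_{M'}$ on simple modules is an isomorphism
$\Phi\colon\Spec Z\to\cM$ of smooth irreducible varieties of dimension $2n$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of part (1)]
The mirrors where two strands meet have $\kappa=1$. Those where a strand meets $o_k$
have $\kappa_k=(-1)^{d_k-1}\prod_iu_{ki}$. The point $o_k$ has $\ell/d_k$ preimages in
$\C/\Lambda$, and $\sum_k(d_k-1)\ell/d_k=2\ell$ is even. Writing $\wedge$ for the
unimodular alternating form on $\Lambda$, we obtain
\[
 \bq(\lambda,\mu)=\prod_k\kappa_k^{(\ell/d_k)\sum_a\lambda_a\wedge\mu_a}
 =q^{-\sum_a\lambda_a\wedge\mu_a}.
\]
So $L'=NL$ if $q$ has finite order $N$, and $L'=0$ otherwise. Now apply Theorem
\ref{intro:A}, noting that $|W|=n!\ell^n$.
\end{proof}

\subsection{Gluing the local characters}\label{subsec:characters}

The exponent of $u_{m1}$ in $q$ is $-1$, so the locus $q=1$ is a torus. Its very general
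points satisfy the following condition:
\begin{equation}\label{eq:generic}
 \text{the only Laurent monomials in }u,t\text{ that equal }1\text{ are the powers of }q.
\end{equation}

Each stabiliser $G_p$ is a product of groups $G(d_k,1,j)$ and symmetric groups. The
Hecke algebra $\HH_p$ of its local model is the corresponding tensor product of
Ariki--Koike and Iwahori--Hecke algebras. We recall their representation theory from
\cite{AK,Ar}. Under \eqref{eq:generic} they are semisimple. The simple modules are given
by seminormal forms that specialise, at the group point, to the simple modules of $G_p$.

For $G(d,1,j)$, with parameters $u_1,\dots,u_d$ and $t$, the simple modules are labelled
by multipartitions $\nu$. The Jucys--Murphy element of a box of content $c$ in the $i$th
component has eigenvalue $u_it^{2c}$. So the full twist $\Delta$, which is the product of
the Jucys--Murphy elements, acts by $t^{2\,\mathrm{ct}(\nu)}\prod_iu_i^{|\nu^{(i)}|}$,
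where $\mathrm{ct}(\nu)$ is the sum of the contents. The numbers $|\nu^{(i)}|$ and
$\mathrm{ct}(\nu)$ are the scalars by which the central elements
\begin{equation}\label{eq:logs}
 \frac1d\sum_{a}\sum_{c=0}^{d-1}\zeta^{-ic}\gamma_a^c
 \qquad\text{and}\qquad
 \frac1d\sum_{a<b}\sum_{c=0}^{d-1}s_{ab}^{(c)}
\end{equation}
of the group algebra act on the corresponding group representation. Here
$\zeta=\exp(2\pi\sqrt{-1}/d)$, the element $\gamma_a$ multiplies the $a$th coordinate by
$\zeta$, and $s_{ab}^{(c)}=\gamma_a^cs_{ab}\gamma_a^{-c}$ for the transposition $s_{ab}$.
Symmetric groups are the case $d=1$, $u_1=1$.

\begin{prop}\label{prop:regular}
Assume \eqref{eq:generic}. Every finite-dimensional $\HH$-module $M$ restricts to a
multiple of the regular representation of $\HH_p$, for every $p\in V$.
\end{prop}

\begin{proof}
The restriction of $M$ to $\HH_p$ determines a character $\chi_p$ of $G_p$. If $p'$ is
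near $p$, then $\chi_{p'}$ is the restriction of $\chi_p$, because branching
multiplicities are constant on the connected set of semisimple parameters. The fixed set
of an element $g\in G$ of finite order is connected. So $\chi(g)=\chi_p(g)$, for any $p$
fixed by $g$, defines a class function on such elements. We must show that $\chi(g)=0$
for $g\neq1$.

An element of finite order permutes the coordinates. Each cycle has a \emph{colour}, the
conjugacy class in $\Gamma$ of its cycle product. This is either trivial or a rotation
about one of the $o_k$. The lengths and colours of the cycles determine the conjugacy
class in $G$.

\emph{Step 1: a determinant identity.}
Let $p$ have $n_k\geq0$ strands at $o_k$ for each $k$, and a non-empty set $J$ of $j$
further strands at one smooth point. Let $p_k$ be obtained by moving the cluster $J$ to
$o_k$, along a system of arcs that meet only at their starting point. Let $\Delta_0$ be
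the full twist of the cluster, and put
\[
 \Theta_k=\Delta_{k,n_k+j}\,\Delta_{k,n_k}^{-1}\in\HH_{p_k},
\]
where the two factors are the full twists about $o_k$ with and without the cluster. These
braids commute with $\HH_p$, and
\begin{equation}\label{eq:lantern}
 \Theta_1\cdots\Theta_m=\Delta_0^{m-2}.
\end{equation}
Indeed, our braid group embeds in the mapping class group by the Birman exact sequence,
and full twists become Dehn twists. For $m=3$, \eqref{eq:lantern} is the lantern
relation, and for $m=4$ it is the product of two lantern relations \cite[\S5.1]{FM}.

Take determinants in \eqref{eq:lantern} on an $\HH_p$-isotypic component of $M$. We obtain
a monomial relation in $u,t$, whose exponents are computed by traces of the elements
\eqref{eq:logs} on the corresponding $G_p$-isotypic components. By \eqref{eq:generic},
the exponent of $u_{ki}$ is independent of $i$ and the exponent of $t$ is zero. These are
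linear conditions on the isotypic projector. So they hold with the projector replaced by
any class sum of $G_p$, and hence by any $g\in G_p$. They read
\begin{gather}
 \sum_{a\in J}\chi(g\gamma_a^c)=0\qquad(0<c<d_k),\label{eq:u}\\
 \sum_k\frac1{d_k}\sum_{\{a,b\}}\sum_{c=0}^{d_k-1}\chi(gs_{ab}^{(c)})
 =(m-2)\sum_{\{a,b\}\subset J}\chi(gs_{ab}).\label{eq:t}
\end{gather}
The elements $\gamma_a$ and $s_{ab}^{(c)}$ are taken in $G_{p_k}$. On the left of
\eqref{eq:t}, the sum is over the pairs of strands at $o_k$ in $p_k$ of which at least one
lies in $J$.

\emph{Step 2: coloured cycles.}
Let $g$ act on $J$ as a $j$-cycle. The $j$ terms of \eqref{eq:u} are then conjugate, so
each is zero. The other cycles of $g$ can have any lengths and colours, for a suitable
choice of the $n_k$. Hence $\chi$ vanishes on every element with a cycle of non-trivial
colour.

\emph{Step 3: permutations.}
Place all the strands outside $J$ at $o_m$, and let $g\in S_n$ have $J$ as one of its
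cycles. Consider the terms on the left of \eqref{eq:t} with $\{a,b\}\subset J$. Those with
$c\neq0$ have coloured cycles and vanish. Those with $c=0$ cancel the right side, because
$\sum_k1/d_k=m-2$. In the remaining terms two cycles merge into one of trivial colour.
Therefore
\begin{equation}\label{eq:merge}
 \sum_{a\in J,\ b\notin J}\chi(gs_{ab})=0.
\end{equation}
Suppose that $\chi(\sigma)\neq0$ for some $\sigma\neq1$ in $S_n$. Choose $\sigma$ so that
its longest cycle is as long as possible, say of length $j+1$. Form $g$ by splitting this
cycle into a $j$-cycle $J$ and a fixed point. If $b$ is a fixed point of $g$, then
$gs_{ab}$ is conjugate to $\sigma$. Otherwise $gs_{ab}$ has a cycle of length at least
$j+2$, and its term vanishes. So the left side of \eqref{eq:merge} is a positive multiple
of $\chi(\sigma)$, a contradiction.

Thus each $\chi_p$ is supported at the identity. It is therefore a multiple of the regular
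character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gdaha}(2)]
By part (1), every simple module has dimension at most $n!\ell^n=\dim\KK_n$. By
Proposition \ref{prop:regular} with $p=0$, it restricts to the regular representation of
$\KK_n$. So all simple modules have dimension equal to the PI degree, and $\HH$ is Azumaya
by the Artin--Procesi theorem \cite[13.7.14]{MR}. The $Z$-module $\ee\HH\ee$ is then
finitely generated and projective. Each of its fibres is a line spanned by $\ee$, so it is
free on $\ee$.
\end{proof}

\subsection{The Deligne--Simpson variety}\label{subsec:ds}

It remains to show that a simple module is determined by the motion of one strand.

\begin{lem}\label{lem:generate}
For very general $(u,t)$ with $q=1$, the algebra $\ee\HH\ee$ is generated by the elements
$\ee\,\omega\,\ee$, where $\omega$ runs over the group generated by $X_1,\dots,X_m$.
\end{lem}

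\begin{proof}
We now use the gauge $\|v\|=\sum_a|v_a|$. Work over the local ring $R$ of the torus $q=1$
at the group point. The idempotent $\ee$ is defined over $R$. Take the base point
$x=\ep x_0$, where $|x_{0,1}|<\dots<|x_{0,n}|$ and $\ep$ is small; we identify these base
points by scaling. Then $\ee$ has degree $O(\ep)$. For $\nu\in\Lambda$, there is a word
$\omega_\nu$ of degree at most $|\nu|+O(\ep)$ that moves the last coordinate from $x_n$ to
$x_n+\nu$. It follows the segment, with small detours around the preimages of the cone
points and of the disc containing the other strands.

Fix $r$, and choose $\delta>0$ so that no $\lambda\in L$ has
$r<\|\lambda\|\leq r+3\delta$. Put $F=\cH(x,x)_{\leq r+\delta}$. For small $\ep$,
Proposition \ref{prop:degree} shows that $F=\cH(x,x)_{\leq r+2\delta}$. It also shows that
$F$ is a finite free $R$-module, whose fibre at the group point is spanned by the elements
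$\lambda w\in G$ with $\|\lambda\|\leq r$. For small $\ep$ it follows that $F$ is stable
under multiplication by $\ee$ on both sides, and that its direct summand $\ee F\ee$ contains
the products
\begin{equation}\label{eq:products}
 (\ee\,\omega_{\nu_1}\ee)\cdots(\ee\,\omega_{\nu_s}\ee),\qquad
 0\leq s\leq n,\quad\textstyle\sum_i|\nu_i|\leq r.
\end{equation}

At the group point, $\ee F\ee$ is spanned by the $W$-orbit sums in $\C[\Lambda^n]$ of vectors
of gauge at most $r$. The element $\ee\,\omega_\nu\ee$ becomes a positive multiple of the orbit
sum of $(\nu,0,\dots,0)$. If all $\nu_i\neq0$, the product \eqref{eq:products} is therefore a
positive multiple of the orbit sum of $(\nu_1,\dots,\nu_s,0,\dots,0)$, plus orbit sums of
vectors with fewer non-zero entries and no greater gauge. By induction on $s$, the products
span $\ee F\ee$ at the group point. By Nakayama's lemma they span it over $R$, and hence on a
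non-empty Zariski open subset of the torus. Intersecting these subsets for $r=1,2,\dots$ proves
the lemma.
\end{proof}

We use the following theorem of Hausel, Letellier and Rodriguez-Villegas. Consider $m$
semisimple conjugacy classes in $GL_D(\C)$, the $k$th having eigenvalue multiplicities
$\mu_{ki}$. Suppose that the product of their determinants is $1$, and that for $0<D'<D$ no
choice of $D'$ eigenvalues from each class has product $1$. Then the variety of tuples in these
classes with product $1$, modulo conjugation, is either empty or is smooth
\cite[Theorem 2.1.5]{HLR1} and connected \cite[Theorem 1.1.1]{HLR2}, of dimension
$(m-2)D^2-\sum_{k,i}\mu_{ki}^2+2$.

\begin{proof}[Proof of Theorem \ref{thm:gdaha}(3)]
We first check that $\Phi$ takes values in $\cM$, as was observed in \cite[\S5]{EGO}. Let $M$ be
simple, so that it is the regular $\KK_n$-module. The simple $\KK_n$-modules that contain the
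trivial character of $\KK_{n-1}$ are obtained by adding one box to the row $(n-1)$ in the
$\ell$th component. Their dimensions are $1$, $n-1$, and $n$ for each of the other components.
As $X_m$ is the last Jucys--Murphy element, it has the required eigenvalues on $M'$, and
$\dim M'=n\ell$. For $k<m$, apply Proposition \ref{prop:regular} to a point with one strand at
$o_k$ and the others at $o_m$. It shows that the eigenvalues of $X_k$ on $M'$ have equal
multiplicities. Since $\HH\ee$ is a projective $Z$-module whose fibres are the simple modules,
the spaces $M'$ form a vector bundle on $\Spec Z$. So $\Phi$ is a morphism.

On $M'$, the idempotent $\ee$ is the projector $P$ onto the eigenline of $X_m$ with eigenvalue
$u_{m\ell}t^{2(n-1)}$. This projector is a polynomial in $X_m$. So for each word $\omega$, the
function $\mathrm{tr}(P\omega)$ is regular on $\cM$, and it pulls back to the element
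$\ee\,\omega\,\ee$ of $\ee\HH\ee\cong Z$. By Lemma \ref{lem:generate}, $\Phi$ is a closed
embedding.

Finally we verify the hypotheses of the theorem above. The product of the determinants is
$q^{-n}=1$. Suppose that a choice of eigenvalues has product $1$. By \eqref{eq:generic} this
product is a power of $q$ as a monomial, so its exponent of $t$ is zero. The choice therefore
includes either none or all of the $n$ eigenvalues involving $u_{m\ell}$. The monomial is then
$q^0$ or $q^{-n}$, and the choice is empty or complete. Hence $\cM$ is smooth and irreducible of
dimension
\[
 (n\ell)^2\Bigl(m-2-\sum_k\frac1{d_k}\Bigr)+\bigl(n^2-(n-1)^2-1\bigr)+2=2n.
\]
By Theorem \ref{thm:centre}, $\Spec Z$ also has dimension $2n$. So the closed embedding $\Phi$ is
an isomorphism.
\end{proof}

\end{document}
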